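# Short Sums of Squares for Positive Polynomials on Compact Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A positivity certificate writes a polynomial that is positive on a compact set as a weighted sum of squares. The theorems of Schmüdgen and Putinar and the multivariate Fejér–Riesz theorem provide such certificates, but with a number of squares that depends on the polynomial. We prove that the dimension alone controls this number. In dimension $d$, at most $264(d+1)^2\,2^d$ squares per weight are needed, whatever the degree, the constraints and, for matrix polynomials, the size. Up to a polynomial factor, this is Pfister's bound for rational functions, now obtained without denominators. The proof uses shortest bases to eliminate the variables one at a time. As consequences, we bound the number of squares in Reznick's uniform-denominator theorem and the number of generators of tight wavelet frames. On the two-dimensional torus, we also find the exact count: two Hermitian squares.

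## 1 Introduction

### 1.1 Spectral Factorization in Several Variables

By the Fejér–Riesz theorem, a nonnegative trigonometric polynomial in one variable is a single Hermitian square $|p|^2$. In several variables, a strictly positive trigonometric polynomial is still a finite sum

$$f=|p_1|^2+\cdots+|p_N|^2, \tag{1}$$

but the bound on $N$ depends on the degree and on the minimum of $f$ [8]. In two variables, nonnegativity is enough [22]. Dritschel [9] treats the matrix case with a number of squares proportional to one of the partial degrees (see also the addendum [10]). The number $N$ matters in filter design, where each square adds a channel [15]. Good estimates for the resulting number of frame generators are listed as an open problem in [3].

### 1.2 Sums of Squares with and without Denominators

The representation (1) is a special case of the theorems of Schmüdgen [24] and Putinar [20] on compact semialgebraic sets. It is natural to ask whether the number of squares in these theorems can be bounded independently of the polynomial.

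When denominators are allowed, the answer is classical. Pfister proved that $2^d$ squares of rational functions suffice in dimension $d$ [18, 19]. Mahé obtained bounds of the same order for strictly positive functions, with denominators that have no real zero [16, 17]. See [14] for recent work on regular functions on surfaces.

Without denominators, the known evidence points the other way. Choi, Dai, Lam, and Reznick showed that the number of squares needed to write a sum of squares is unbounded on every real variety of dimension at least three [4]. Their examples have zeros. For strictly positive polynomials and $d\ge3$, we know of no earlier bound that is independent of the degree, even on the sphere or the torus.

### 1.3 Shortest Bases

We obtain such a bound in every dimension (Theorem 1). Our starting point is an idea of Goujon, Aziznejad, Naderi, and Unser [12]. They show that generators of minimal total support have linearly independent slices, because a dependent slice could be removed. They then use this independence to control the Gramian.

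We apply the same extremal argument to Gramians over Laurent polynomials, where it forces the Gramian of a shortest basis to be constant. Over a field, this conclusion is due to Djoković [7], and the shortening operation is the column reduction behind minimal bases [11]. We use a version with parameters to remove one variable at a cost that does not depend on the degree. The local pieces are then glued by a positive partition of unity, a device that we take from Scheiderer [22]. What makes the count possible is that this partition of unity can itself be made short.

Section 2 states the main theorem and collects the classical tools. Section 3 develops shortest bases with parameters. Section 4 builds the certificates, and Section 5 gives the applications.

## 2 Formulation of the Problem

### 2.1 Positivity Certificates

Let $B$ be a finitely generated commutative $\mathbb R$-algebra. Its *real points* are the $\mathbb R$-algebra homomorphisms $B\to\mathbb R$. Given $g_1,\dots,g_s\in B$, we set $g_0=1$ and denote by $K$ the set of real points at which all the $g_i$ are nonnegative.

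**Definition 1.** A matrix in $B^{m\times m}$ is a *sum of $N$ squares* if it equals $\sum_{l=1}^N X_l^TX_l$ with $X_l\in B^{m\times m}$. Equivalently, it equals $X^TX$ with $X\in B^{Nm\times m}$.

**Definition 2.** The family $(g_i)$ is *Archimedean* if, for every $b\in B$, there are $M\in\mathbb R$ and sums of squares $\sigma_i\in B$ with $M+b=\sum_{i=0}^s g_i\sigma_i$.

This condition implies that $K$ is compact. Conversely, if $K$ is compact, then the products of distinct $g_i$ form an Archimedean family [24]. Our main result therefore covers the settings of both Putinar and Schmüdgen. If the set of all real points is compact, one can take $s=0$.

**Theorem 1 (Short certificates).** *Let $d\ge1$, let $B$ have Krull dimension at most $d$, and let $(g_i)$ be Archimedean. If the symmetric matrix $F\in B^{m\times m}$ is positive definite at every point of $K$, then*

$$F=\sum_{i=0}^s g_iS_i, \tag{2}$$

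*where each $S_i$ is a sum of $N_d=264(d+1)^2\,2^d$ squares.*

For $d\geq3$, strict positivity cannot be replaced by the mere existence of a representation (2), by [4]. The bound must also grow with $d$: in $\mathbb R[x_0,\dots,x_d]/(1+\sum x_k^2)$, which has no real point, the element $-1$ needs $d+1$ squares [6].

### 2.2 Quoted Results

Besides standard commutative algebra, we use the following facts.

- **(Q1)** Under the hypotheses of Theorem 1, (2) holds with some sums of squares $S_i$ (Putinar [20] for $m=1$, Scherer and Hol [23] in general). To pass from polynomial rings to $B$, one adds the defining equations of $B$, with both signs, to the constraints.
- **(Q2)** In a field of transcendence degree at most $e$ over $\mathbb R$, every nonzero sum of squares is represented by every quadratic form $\langle1,a_1\rangle\otimes\cdots\otimes\langle1,a_e\rangle$ with $a_k\ne0$. In particular, it is a sum of $2^e$ squares [18, 19].
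- **(Q3)** If $B$ has no real point, then $-1$ is a sum of squares in $B$. Every nonnegative element of $\mathbb R(x_1,\dots,x_e)$ is a sum of squares [5].
- **(Q4)** A real polynomial that is nonnegative on $[\delta,M]$, $\delta<M$, has the form $(x-\delta)p(x)^2+(M-x)q(x)^2$. This is the Markov–Lukács form of the Fejér–Riesz theorem.

### 2.3 Local Denominators

Let $P_e=\mathbb R[x_1,\dots,x_e]$. The letter $Z$ always denotes a nonempty finite subset of $\mathbb C^e$ that is closed under conjugation. For a $P_e$-algebra $B$, we obtain $B_Z$ by inverting all $h\in P_e$ that have no zero in $Z$. If $B$ is finite over $P_e$, then $B_Z$ has finitely many maximal ideals, with residue fields $\mathbb R$ or $\mathbb C$.

**Lemma 1.** *Suppose that $\mathcal H\subset P_e$ contains, for every $Z$, a polynomial without a zero in $Z$. Then some $h_0,\dots,h_e\in\mathcal H$ generate the unit ideal.*

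*Proof.* Given $h_0,\dots,h_{j-1}$, choose $Z$ to meet every irreducible component of their common zero set in $\mathbb C^e$, and choose $h_j$ without a zero in $Z$. The dimension of the common zero set drops at each step, so that $h_0,\dots,h_e$ have no common zero. The Nullstellensatz concludes the proof. ∎

The next lemma is due to Mahé [16]. The one after it combines his bound with the multiplicativity of Pfister forms over semilocal rings [1]. We include the proofs to fix the constants.

**Lemma 2.** *If $B$ has dimension at most $e$ and no real point, then $-1$ is a sum of $2^{e+1}+e-1$ squares in $B$.*

*Proof.* Invert all the elements that lie outside the minimal primes of $B$. The result is a product of local Artinian rings. By (Q2) and (Q3), $-1$ is a sum of $2^e$ squares in each residue field. The same then holds in the product, because $1+\nu$ is the square of a unit when $\nu$ is nilpotent. This settles $e=0$.

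For $e\ge1$, clearing denominators gives $h^2+\sigma=0$, where $\sigma$ is a sum of $2^e$ squares and $\dim B/(h)\le e-1$. By induction, $1+\beta=hq$, where $\beta$ is a sum of $2^e+e-2$ squares. Squaring yields $-1=2\beta+\beta^2+q^2\sigma$. ∎

**Lemma 3.** *Let $B$ be finite over $P_e$ and let $r=2^{e+2}$. If $u\in B$ is positive at every real point of $B$ and invertible in $B_Z$, then $uI_r=X^TX$ for some $X\in B_Z^{r\times r}$.*

*Proof.* We first show that, if $n$ is a power of two and $v=y^Ty$ is a unit with $y\in B_Z^n$, then $vI_n=X^TX$ for a square matrix $X$. This is clear for $n=1$.

For $n\ge2$, the irreducible group $SO_n(\mathbb C)$ is transitive on each quadric $y^Ty=\text{const}\neq0$, and $SO_n(\mathbb R)$ is Zariski dense in it. There are finitely many maximal ideals. After a generic real rotation, the sums of squares $v_1,v_2$ of the two halves of $y$ are therefore both units. By induction, $v_kI=X_k^TX_k$, and we take

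$$X=\begin{pmatrix}X_1&X_2\\X_2&-X_2^{-T}X_1^TX_2\end{pmatrix}.$$

Now, $B[\xi]/(\xi^2+u)$ has no real point. Lemma 2 gives $-1=\sum(a_l+b_l\xi)^2$, hence $u\beta=1+\alpha$ with $\alpha=\sum a_l^2$ and $\beta=\sum b_l^2$. For $\lambda\in\mathbb R$, set $v=(1-\lambda^2u)^2\beta+4\lambda^2$. Then

$$uv=(1-\lambda^2u)^2\alpha+(1+\lambda^2u)^2 .$$

Over each residue field, $v$ is a nonzero polynomial in $\lambda$, so we can choose $\lambda$ such that $v$ is a unit. Both $v$ and $uv$ are sums of $2^{e+1}+e\le r$ squares, and the first part applies to them. The units that satisfy the conclusion of the lemma form a group, which thus contains $u$. ∎

## 3 Shortest Bases with Parameters

Let $\mathbb T$ be the unit circle and let $O=(P_e)_Z\otimes_{\mathbb R}\mathbb C$. The maximal ideals of $O$ correspond to the points of $Z$. For matrices over $O[z^{\pm1}]$, we write

$$X^*(x,z)=\overline{X(\bar x,1/\bar z)}^{\,T},\qquad X_a=X(a,\cdot)\quad(a\in Z).$$

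Note that $(X^*)_a=(X_{\bar a})^*$. We regard a Hermitian matrix $G=G^*$ as a Gramian, which a change of basis $E$ turns into $E^*GE$.

**Theorem 2 (Constant Gramian).** *Let $G\in O[z^{\pm1}]^{n\times n}$ be Hermitian with $\det G=1$. Suppose that $G_a$ is positive definite on $\mathbb T$ for every real $a\in Z$. Then $E^*GE$ is independent of $z$ for some $E\in GL_n(O[z^{\pm1}])$.*

We begin with the case without parameters. Let $L$ be a field with an involution, extended to $L[z^{\pm1}]$ by $z^*=z^{-1}$. The *slices* of a vector of Laurent polynomials are its coefficient vectors.

**Lemma 4.** *Let $G\in GL_n(L[z^{\pm1}])$ be Hermitian, with $v^*Gv\ne0$ for all $v\neq0$. Then $E^*GE\in L^{n\times n}$ for some $E\in SL_n(L[z])$.*

*Proof.* Let $E\in SL_n(L[z])$ have columns $v_i$. Define the length $k_i$ as the highest power of $z$ in $Gv_i$, and let $\ell_i\in L^n$ be the corresponding slice. If $k_i<0$, then the self-adjoint element $v_i^*Gv_i$ contains only negative powers and vanishes. Hence $k_i\ge0$, and we can choose a *shortest basis*, namely one that minimizes $\sum k_i$.

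Its slices $\ell_i$ are linearly independent. Indeed, suppose that $\sum\lambda_i\ell_i=0$ nontrivially, and let $j$ maximize $k_j$ among the indices with $\lambda_j\ne0$. Replacing $v_j$ by $\sum_i(\lambda_i/\lambda_j)z^{k_j-k_i}v_i$ preserves the determinant and lowers $k_j$, a contradiction.

It follows that the highest power in $\det(GE)=\det G$ is $\sum k_i$. But $\det G$ is a self-adjoint unit, so it lies in $L$. All the $k_i$ are therefore zero. The Hermitian matrix $E^*(GE)$ then contains no positive power of $z$, and so it is constant. ∎

The passage to parameters is a Nakayama argument, in the spirit of Horrocks [13].

*Proof of Theorem 2.* For a real $a\in Z$, let $E_a$ be given by Lemma 4 for $G_a$. For each nonreal pair $\{a,\bar a\}\subset Z$, set $E_a=G_a^{-1}$ and $E_{\bar a}=I$.

Since $\mathbb C[z^{\pm1}]$ is Euclidean, each $E_a$ is a product of elementary matrices. In these factors, multiply the off-diagonal entries by a polynomial in $x$ that equals $1$ at $a$ and $0$ on $Z\setminus\{a\}$. The product over all $a$ is a matrix $E\in SL_n(O[z^{\pm1}])$ with the prescribed values. After replacing $G$ by $E^*GE$, we may assume that every $G_a$ is a constant invertible matrix.

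Let $[\,\cdot\,]_+$ retain the nonnegative powers of $z$, and consider the $O$-linear map

$$T:O[z]^n\to O[z]^n,\qquad Tv=[Gv]_+ .$$

Because $G^{-1}$ is a Laurent polynomial, the range of $T$ contains $z^kO[z]^n$ for some $k$. The cokernel is thus finitely generated over $O$. Modulo the maximal ideal of $a$, the map $T$ is multiplication by $G_a$, which is onto. By Nakayama's lemma, $T$ is onto.

Choose $V\in O[z]^{n\times n}$ with $[GV]_+=I$, so that its columns have length zero. As in Lemma 4, $V^*GV$ is independent of $z$. Moreover, $V_a=G_a^{-1}$ for all $a\in Z$. Hence $(\det V)^*\det V\in O$ has no zero in $Z$, and $V$ is invertible over $O[z^{\pm1}]$. ∎

Theorem 2 yields short sums of squares whose denominators do not involve $z$.

**Proposition 1.** *Let $c=c^*=\sum_{|k|\le D}c_k(x)z^k$ with $c_k\in\mathbb C[x_1,\dots,x_e]$, $D\ge1$, and $c_D=\pm1$. Suppose that $c>0$ on $\mathbb R^e\times\mathbb T$. Then, for every $Z$, there is $h\in P_e$ without a zero in $Z$ such that $h^2c$ is a sum of $2^{e+3}$ Hermitian squares $y^*y$, with $y\in\mathbb C[x][z^{\pm1}]$.*

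*Proof.* Write $z=\mathrm e^{\mathrm i\theta}$ and let $C=P_e[\cos\theta,\sin\theta]$ be the ring of self-adjoint elements. The algebra $C/(c)$ has no real point. It is finite over $P_e$ because $c_{\pm D}$ are units. We apply Lemma 3 to it, with $u=-1$ and $r=2^{e+2}$. This gives $J,Q\in C_Z^{r\times r}$ with $I+J^*J=cQ$. Set

$$G=\begin{pmatrix}cI&J\\J^*&Q\end{pmatrix},\qquad W=\begin{pmatrix}I&-J\\0&cI\end{pmatrix}.$$

Then

$$GW=\begin{pmatrix}cI&0\\J^*&I\end{pmatrix},\qquad W^*GW=cI_{2r}.$$

The first identity shows that $\det G=1$. The second shows that $G_a$ is positive definite on $\mathbb T$ for real $a\in Z$. By Theorem 2, some $G_0=E^*GE$ is independent of $z$, and $Y=E^{-1}W$ satisfies $Y^*G_0Y=cI_{2r}$.

Choose $z_0\in\mathbb T$ such that $u=c(\cdot,z_0)\in P_e$ has no zero in $Z$, and let $Y_0=Y(\cdot,z_0)$. Since $Y_0^*G_0Y_0=uI_{2r}$, the matrix $Y_0$ is invertible over $O$. As $u>0$ on $\mathbb R^e$, Lemma 3 gives $uI_{2r}=X^*X$ with $X$ square. Consequently,

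$$cI_{2r}=(XY_0^{-1}Y)^*(XY_0^{-1}Y).$$

It remains to take the first column of $XY_0^{-1}Y$ and to clear its denominators. ∎

## 4 Construction of Short Certificates

We first work on the cube. Let $\rho_0=1$ and $\rho_k=1-x_k^2$. We denote by $\mathcal C_n(N)$ the set of sums of at most $N$ terms $p^2\rho_k$, with $p\in P_n$ and $0\le k\le n$. This set is stable under multiplication by a square.

### 4.1 Elimination Step

At this stage, we allow an arbitrarily large additive constant. This freedom lets us remove the denominators of Proposition 1 by taking differences.

**Proposition 2.** *Let $n\ge1$ and $a\in P_n$. Then $M+a\in\mathcal C_n(n2^{n+6})$ for all sufficiently large $M\in\mathbb R$.*

*Proof.* Substitute $x_n=\cos\theta=(z+z^{-1})/2$. Choose $D\geq1$ larger than the degree of $a$ in $x_n$, and write

$$a=\tilde a+(1+z^D)^*(1+z^D).$$

The extreme coefficients of $\tilde a$ equal $-1$. Choose $\lambda\in P_{n-1}$ with $\lambda>|\tilde a|$ on $\mathbb R^{n-1}\times\mathbb T$. Proposition 1 applies to both $c_\pm=\lambda\pm\tilde a$, and the product of the two denominators serves for both signs.

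By Lemma 1, there are $h_0,\dots,h_{n-1}\in P_{n-1}$ that generate the unit ideal and for which each $h_j^2c_\pm$ is a sum of $2^{n+2}$ Hermitian squares. The $h_j^2$ also generate the unit ideal, and every polynomial is a difference of two squares. Hence $\sum_j(p_j^2-q_j^2)h_j^2=1$ with $p_j,q_j\in P_{n-1}$. It follows that

$$\sum_j\left(p_j^2h_j^2c_++q_j^2h_j^2c_-\right)=\tilde a+b,\qquad b=\lambda\sum_j(p_j^2+q_j^2)h_j^2\in P_{n-1}.$$

Thus $a+b$ is a sum of $n2^{n+3}+1$ Hermitian squares.

Each Hermitian square is a sum of two squares $(p+q\sin\theta)^2$ with $p,q\in P_n$. Averaging over $\theta\mapsto-\theta$ fixes $a+b$ and replaces such a square by $p^2+q^2\rho_n$. Therefore,

$$a+b\in\mathcal C_n(n2^{n+5}+4).$$

If $n=1$, then $M-b$ is a square for large $M$, and $69\le2^7$. If $n\ge2$, then $M-b\in\mathcal C_{n-1}((n-1)2^{n+5})$ for large $M$, by induction. Adding the two expressions gives at most $n2^{n+6}$ terms. ∎

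### 4.2 Partition of Unity

**Proposition 3.** *If $h_0,\dots,h_d\in P_d$ generate the unit ideal, then*

$$1=\sum_{j=0}^d\alpha_jh_j^2,\qquad\alpha_j\in\mathcal C_d(d2^{d+7}+d+1).$$

*Proof.* We may replace the $h_j$ by multiples, and so assume that $\sum h_j=1$. Write $\sum\beta_jh_j^2=1$ with $\beta_j\in P_d$. Set $t=\sum h_j^2$ and $\delta=1/(d+1)$. Then

$$t-\delta=\sum_j(h_j-\delta)^2\in\mathcal C_d(d+1).$$

By Proposition 2, there is $M>1$ such that $M-t$ and all the $M+\beta_j$ belong to $\mathcal C_d(d2^{d+6})$. Consider the univariate polynomials

$$\varepsilon(x)=\Big(1-\frac xM\Big)^{2\nu},\qquad\gamma(x)=\frac{1-\varepsilon(x)}x=\frac1M\sum_{k=0}^{2\nu-1}\Big(1-\frac xM\Big)^k.$$

On $[\delta,M]$, we have that $\gamma\ge1/M$, while $\varepsilon\to0$ uniformly as $\nu\to\infty$. For large $\nu$, (Q4) thus gives $\gamma-M\varepsilon=(x-\delta)p^2+(M-x)q^2$. Define

$$\alpha_j=\gamma(t)+\varepsilon(t)\beta_j=\varepsilon(t)(M+\beta_j)+p(t)^2(t-\delta)+q(t)^2(M-t).$$

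The first expression shows that $\sum\alpha_jh_j^2=t\gamma(t)+\varepsilon(t)=1$. Since $\varepsilon(t)$ is a square, the second gives the announced number of terms. ∎

### 4.3 Gluing Step

*Proof of Theorem 1.* By Noether normalization, there is a homomorphism $P_d\to B$ that makes $B$ finite over $P_d$. After rescaling the $x_k$, all the $\rho_k$ are positive on $K$. For small $\eta>0$, (Q1) applies to $\rho_kF-\eta(g_0+\cdots+g_s)I$. Hence

$$\rho_kF=\sum_{i=0}^sg_iH_{ik},\qquad k=0,\dots,d, \tag{3}$$

where $H_{ik}-\eta I$ is positive semidefinite at every real point of $B$.

Let $r=2^{d+2}$ and fix $Z$. Choose $\epsilon\in(0,\eta)$ such that the leading principal minors of all the $H_{ik}-\epsilon I$ are units in $B_Z$. This excludes only finitely many values. These minors are positive at every real point, so Lemma 3 applies to them.

Gaussian elimination shows that $H_{ik}-\epsilon I$ is congruent over $B_Z$ to a diagonal matrix whose entries are ratios of such minors. Therefore $I_r\otimes(H_{ik}-\epsilon I)$ has a square factor over $B_Z$. We append the rows of $\sqrt\epsilon\,I_{rm}$ and clear the denominators. This gives $h\in P_d$, without a zero in $Z$, such that

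$$h^2\,I_r\otimes H_{ik}=X_{ik}^TX_{ik},\qquad X_{ik}\in B^{2rm\times rm}, \tag{4}$$

for all $i$ and $k$. Multiply (4) by $p\otimes I_m$ on the right and by its transpose on the left. We find that

$$h^2(p^Tp)H_{ik}\ \text{ is a sum of $2r$ squares, for every }p\in P_d^{\,r}. \tag{5}$$

Lemma 1 provides $h_0,\dots,h_d$ that satisfy (5) and generate the unit ideal. Let the $\alpha_j$ be given by Proposition 3. We group the terms of $\alpha_j$ into packets $(p^Tp)\rho_k$ with $p\in P_d^{\,r}$, padding with zeros if needed. As there are $d+1$ values of $k$, the number of packets is at most

$$\frac{d2^{d+7}+(d+1)+(d+1)(r-1)}{r}=33d+1.$$

By (3),

$$F=\sum_j\alpha_jh_j^2F=\sum_{i=0}^sg_i\sum_{j=0}^d\ \sum_{\text{packets }(p,k)\text{ of }\alpha_j}h_j^2(p^Tp)H_{ik}.$$

By (5), the coefficient of each $g_i$ is a sum of $(d+1)(33d+1)2^{d+3}\le N_d$ squares. ∎

## 5 Applications

### 5.1 Uniform Denominators in Hilbert's 17th Problem

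Reznick proved that a positive definite form becomes a sum of squares after multiplication by a large power of $|x|^2=x_1^2+\cdots+x_n^2$ [21]. His theorem fixes the denominator, whereas Pfister's fixes the number of squares. Both can be controlled at once.

**Corollary 1.** *Let $f$ be a positive definite form in $n\ge2$ variables. For all sufficiently large $\nu$, the form $|x|^{2\nu}f$ is a sum of $(n+1)N_{n-1}$ squares of forms.*

*Proof.* By Theorem 1, $f=\sum_lp_l^2$ on the unit sphere, with $N_{n-1}$ terms. Let $D=\nu+\frac12\deg f$ exceed the degrees of the $p_l$. Split $p_l$ into its even and odd parts, and homogenize them with powers of $|x|^2$ to forms $u_l$ and $v_l$ of degrees $D$ and $D-1$. Since $f$ is even, $f=\sum(u_l^2+v_l^2)$ on the sphere. By homogeneity, $|x|^{2\nu}f=\sum u_l^2+|x|^2\sum v_l^2$. ∎

### 5.2 Spectral Factorization on $\mathbb T^d$

From now on, $R_d=\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$, and $X^*$ is the conjugate transpose on $\mathbb T^d$.

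**Corollary 2.** *If $H\in R_d^{m\times m}$ is positive definite on $\mathbb T^d$, then $H=X^*X$ for a matrix $X$ over $R_d$ with $2mN_d$ rows.*

*Proof.* Write $H=H_1+\mathrm iH_2$, where $H_1$ and $H_2$ are real-valued on $\mathbb T^d$, and set

$$F=\begin{pmatrix}H_1&-H_2\\H_2&H_1\end{pmatrix},\qquad C=\frac1{\sqrt2}\begin{pmatrix}I\\-\mathrm iI\end{pmatrix}.$$

Then $F$ is positive definite and $H=C^*FC$. Apply Theorem 1 to $F$, with $s=0$. ∎

### 5.3 The Exact Count on $\mathbb T^2$

In two variables, a second minimality argument replaces the gluing and gives the optimal result. Zeros are now allowed.

**Theorem 3.** *If $H\in R_2^{m\times m}$ is positive semidefinite on $\mathbb T^2$, then $H=X^*X$ with $X\in R_2^{(m+1)\times m}$. For every $m$, the number $m+1$ is optimal. In particular, every nonnegative bivariate trigonometric polynomial has the form $|p|^2+|q|^2$.*

*Proof.* Name the variables $z$ and $w$, and let $n=m+1$ and $\mathbb F=\mathbb C(z,w)$. We start from a rational factor and remove its denominators, as Cassels did in one variable [2].

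*A rational factor.* The self-adjoint elements of $\mathbb F$ form a rational function field in two variables over $\mathbb R$. Let $a,b$ be nonzero and nonnegative on $\mathbb T^2$. By (Q2) and (Q3), $\langle1,1,ab,ab\rangle$ represents $a$. Hence the Hermitian form $\operatorname{diag}(1,ab)$ represents $a$ and, by a comparison of determinants, is congruent to $\operatorname{diag}(a,b)$.

A nonzero $H$ is therefore congruent over $\mathbb F$ to some $\operatorname{diag}(1,\dots,1,a,0,\dots,0)$. By (Q2), $a$ is a sum of two Hermitian squares. This gives $H=X^*X$ with $X\in\mathbb F^{n\times m}$.

*Denominators in $z$.* Let $L=\mathbb C(w)$ and $A=L[z^{\pm1}]$, a principal ideal domain. For an $A$-lattice $\Lambda\subset\mathbb F^n$ of rank $n$, let $\Lambda^\#=\{v:v^*\Lambda\subset A\}$. Choose $p\in A\setminus\{0\}$ such that $p^*X$ has entries in $A$. Then $\Lambda_0=XA^m+pA^n$ satisfies $\Lambda_0\subset\Lambda_0^\#$. The lattice $\Lambda=\Lambda_0+(A^n\cap\Lambda_0^\#)$ is self-dual, since

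$$\Lambda^\#=\Lambda_0^\#\cap(A^n+\Lambda_0)=\Lambda.$$

Its Gramian is thus invertible over $A$. By Lemma 4, $\Lambda$ has a basis $V$ for which $V^*V$ is independent of $z$. Write $X=VC$ with $C$ over $A$, and choose $z_0\in\mathbb T$ that is not a pole of $V$. Then $V(z_0)C\in A^{n\times m}$ is again a factor of $H$.

*Denominators in $w$.* We now have $Y^*Y=q^*qH$ with $Y\in R_2^{n\times m}$ and $0\ne q\in\mathbb C[w]$. Choose such a pair with $q$ of least degree, and suppose that $q(a)=0$. Then $a\ne0$, since $w^*w=1$. Also $|a|\neq1$, since otherwise $Y(z,a)=0$ and $w-a$ could be cancelled.

We claim that every matrix in $SL_n(\mathbb C[z^{\pm1}])$ is the value at $w=a$ of a unitary matrix over $R_2$. The values at $a$ of the unitary $2\times2$ matrices of determinant one over $\mathbb C[w^{\pm1}]$ form a group. It contains $SU(2)$ and $\Delta=\operatorname{diag}(a,a^{-1})$. As $U$ ranges over $SU(2)$ and $k$ over $\mathbb N$, the norm of $\Delta^kU\Delta^{-k}$ takes every value in $[1,\infty)$. By the singular-value decomposition, the group is $SL_2(\mathbb C)$. Conjugation by $\operatorname{diag}(z^k,1)$ then produces all elementary matrices with a monomial entry. These generate $SL_n(\mathbb C[z^{\pm1}])$, which proves the claim.

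After multiplying $Y$ by a unitary matrix, we may thus assume that it has row blocks $Y_1$ and $Y_2$, where $Y_2(z,a)=0$ and the rows of $Y_1(z,a)$ are linearly independent over $\mathbb C(z)$. Evaluating $Y^*Y=q^*qH$ at $w=a$ gives $(Y_1^*)(z,a)\,Y_1(z,a)=0$, hence $(Y_1^*)(z,a)=0$.

With $\pi=w-a$, the blocks $Y_1/\pi^*$ and $Y_2/\pi$ are therefore Laurent polynomials. They form a solution with $q/\pi$ in place of $q$, a contradiction. So $q$ is constant.

*Optimality.* Let $c=5+z+z^{-1}+w+w^{-1}$. A nontrivial factorization of $zc=z^2+(5+w+w^{-1})z+1$ would express $5+w+w^{-1}$ as a sum of two monomials. Thus $c$ is irreducible and is not of the form $p^*p$. Taking determinants, we see that $\operatorname{diag}(1,\dots,1,c)$ has no factor with $m$ rows. ∎

### 5.4 Tight Wavelet Frames

Let $u\in R_d^{\,q}$ be the normalized polyphase vector of a refinement mask, where $q$ is the modulus of the determinant of the dilation matrix. By the unitary extension principle, a factorization

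$$I_q-uu^*=X^*X,\qquad X\in R_d^{n\times q}, \tag{6}$$

yields a tight wavelet frame with $n$ compactly supported generators. It requires that $f=1-u^*u\ge0$ on $\mathbb T^d$, and $f$ then vanishes at $\mathbf 1=(1,\dots,1)$. The existence of such frames is studied in [3]. We obtain bounds that do not depend on the length of the mask.

**Corollary 3.** *Suppose that $f\ge0$ on $\mathbb T^d$.*

1. *If $d=2$, then (6) holds with $n=q+1$.*
2. *If $\mathbf 1$ is the only zero of $f$ on $\mathbb T^d$ and the Hessian there is positive definite, then (6) holds with $n=q+2dN_d$.*

*Proof.* The first statement follows from Theorem 3. For the second, let $v=(1-z_1,\dots,1-z_d)^T$. Taylor expansion at $\mathbf1$ gives $f=v^*H_0v$, where $H_0\in R_d^{d\times d}$ is Hermitian and $H_0(\mathbf1)$ is half the Hessian. With $t=v^*v/(4d)\in[0,1]$, set

$$H=(1-t)^\nu H_0+\frac f{4d}\sum_{k=0}^{\nu-1}(1-t)^k\,I_d .$$

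Then $v^*Hv=f$. On a fixed neighborhood of $\mathbf 1$, the matrix $H$ is positive definite for every $\nu$. Elsewhere, the second term is bounded below and the first tends uniformly to zero. For large $\nu$, Corollary 2 therefore gives $f=y^*y$ with $y\in R_d^{2dN_d}$. Following Lai and Stöckler [15], we obtain $X$ by stacking $I_q-uu^*$ and $yu^*$. ∎

## 6 Conclusion

We have shown that the number of squares in the certificates of Schmüdgen, Putinar, and Fejér–Riesz can be bounded in terms of the dimension alone. A shortest basis makes a Gramian independent of one variable, and this lets us eliminate that variable at a fixed cost. On the two-dimensional torus, the count is exact. We have not estimated the degrees of the squares, and we have not determined the optimal bound in Theorem 1, which lies between $d+1$ and $264(d+1)^2\,2^d$.

## References

[1] R. Baeza, *Quadratic Forms over Semilocal Rings*, Lecture Notes in Mathematics 655, Springer, 1978.

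[2] J. W. S. Cassels, On the representation of rational functions as sums of squares, Acta Arith. 9 (1964) 79–82.

[3] M. Charina, M. Putinar, C. Scheiderer, J. Stöckler, A real algebra perspective on multivariate tight wavelet frames, arXiv:1202.3596.

[4] M. D. Choi, Z. D. Dai, T. Y. Lam, B. Reznick, The Pythagoras number of some affine algebras and local algebras, J. Reine Angew. Math. 336 (1982) 45–82.

[5] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[6] Z. D. Dai, T. Y. Lam, C. K. Peng, Levels in algebra and topology, Bull. Amer. Math. Soc. 3 (1980) 845–848.

[7] D. Ž. Djoković, Hermitian matrices over polynomial rings, J. Algebra 43 (1976) 359–374.

[8] M. A. Dritschel, On factorization of trigonometric polynomials, Integral Equations Operator Theory 49 (2004) 11–42.

[9] M. A. Dritschel, Factoring non-negative operator valued trigonometric polynomials in two variables, arXiv:1811.06005.

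[10] M. A. Dritschel, I. Klep, S. McCullough, J. Volčič, Addendum to "Factoring non-negative operator valued trigonometric polynomials in two variables", arXiv:2608.23073.

[11] G. D. Forney, Minimal bases of rational vector spaces, with applications to multivariable linear systems, SIAM J. Control 13 (1975) 493–520.

[12] A. Goujon, S. Aziznejad, A. Naderi, M. Unser, Shortest-support multi-spline bases for generalized sampling, arXiv:2012.08954.

[13] G. Horrocks, Projective modules over an extension of a local ring, Proc. London Math. Soc. 14 (1964) 714–718.

[14] T. Kowalczyk, Sums of squares of regular functions on rational surfaces, arXiv:2407.20378.

[15] M.-J. Lai, J. Stöckler, Construction of multivariate compactly supported tight wavelet frames, Appl. Comput. Harmon. Anal. 21 (2006) 324–348.

[16] L. Mahé, Théorème de Pfister pour les variétés et anneaux de Witt réduits, Invent. Math. 85 (1986) 53–72.

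[17] L. Mahé, Level and Pythagoras number of some geometric rings, Math. Z. 204 (1990) 615–629.

[18] A. Pfister, Zur Darstellung definiter Funktionen als Summe von Quadraten, Invent. Math. 4 (1967) 229–237.

[19] A. Pfister, *Quadratic Forms with Applications to Algebraic Geometry and Topology*, Cambridge University Press, 1995.

[20] M. Putinar, Positive polynomials on compact semi-algebraic sets, Indiana Univ. Math. J. 42 (1993) 969–984.

[21] B. Reznick, Uniform denominators in Hilbert's seventeenth problem, Math. Z. 220 (1995) 75–97.

[22] C. Scheiderer, Sums of squares on real algebraic surfaces, Manuscripta Math. 119 (2006) 395–410.

[23] C. W. Scherer, C. W. J. Hol, Matrix sum-of-squares relaxations for robust semi-definite programs, Math. Program. 107 (2006) 189–211.

[24] K. Schmüdgen, The $K$-moment problem for compact semi-algebraic sets, Math. Ann. 289 (1991) 203–206.
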